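\documentclass[a4paper,twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cell}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Absolute continuity and dimension of SRB-measures for almost all piecewise affine maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study piecewise affine maps of $\R^d$ with arbitrary pieces and any number of expanding and contracting directions. For almost every choice of the affine branches, each hyperbolic SRB-measure is absolutely continuous if the sum of its Lyapunov exponents is positive, and satisfies the Kaplan--Yorke formula otherwise. No transversality condition is imposed on the overlaps. Among the uniformly hyperbolic volume-expanding maps with a given polyhedral partition, an open set of full measure has absolutely continuous SRB-measures.
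\end{abstract}

\section{Introduction}

Pesin \cite{Pesin} constructed Sinai--Ruelle--Bowen measures (SRB-measures) for hyperbolic maps with singularities. Schmeling and Troubetzkoy \cite{ST} extended the theory to maps that are not injective. Such a map can expand volume, and the basic question is whether its SRB-measures then have densities. If volume is contracted, the question is whether their dimension is the Lyapunov dimension, as Kaplan and Yorke conjectured for typical systems \cite{FKYY}. The fat baker's transformations of Alexander and Yorke \cite{AY}, together with Solomyak's theorem \cite{Sol}, show that one should expect a positive answer for almost every parameter, but not for every parameter.

Persson \cite{Persson} proved almost sure absolute continuity for piecewise affine maps of the plane with diagonal linear parts. His theorem needs contraction rates below $0.68$, a restriction on the translations, and a strong form of area expansion. The first two assumptions provide transversality for power series. Under a geometric transversality condition, he later computed the dimension of planar attractors with overlaps \cite{PerssonDim}. For maps with no contracting direction, absolutely continuous invariant measures were found by Buzzi \cite{Buzzi} and Tsujii \cite{TsujiiPL}.

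More is known when the map may be perturbed in a function space. Tsujii treated solenoidal attractors \cite{TsujiiFat} and partially hyperbolic surface endomorphisms \cite{TsujiiActa}. Skew products in higher dimensions are studied in \cite{BB,GPU}. For a piecewise affine map only finitely many parameters are available, and the measure itself changes with them.

There are related results on self-affine measures. The almost sure results of \cite{JPS} require all norms to be less than $1/2$. Hochman and Rapaport \cite{HR} dealt with overlaps in the plane. Li, Pan and Zhang \cite{LPZ} expressed the dimension in $\R^d$ through the entropy that survives the overlaps, but did not determine this entropy.

In this article both questions are answered for almost every piecewise affine map, in every dimension, for all hyperbolic SRB-measures (Theorem~\ref{the:main}). The exceptional set of branches does not depend on the pieces. For uniformly hyperbolic volume-expanding maps, absolute continuity also persists under perturbations (Theorem~\ref{the:open}). We use linear parts in general position, so the diagonal maps of \cite{Persson} are not themselves covered. Measures with zero exponents are not treated.

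The main step, Proposition~\ref{prop:main}, determines the entropy lost in overlaps. We multiply all linear parts by a parameter $t$ and consider the orbits that arrive at the same point. As $t$ varies they need not separate at first order. We show that the orders of separation define a filtration by sums of Oseledets spaces. A suitable collection of derivatives with respect to $t$ is then determined by the point, and does separate in sufficiently many directions. This replaces transversality. It follows that the unstable spaces of the different pasts of a point span $\R^d$, and a theorem of De Philippis and Rindler \cite{DPR} gives the density.

Several ideas are borrowed. We use Ledrappier's invariance principle \cite{Led}, combined with product structure as in \cite{BV}, and the local entropy averages of Hochman and Shmerkin \cite{HS}. Higher derivatives in the parameter appear in \cite{Hochman}, and exceptional sets common to all ergodic measures in \cite{BSS}. The principle that transversal unstable manifolds produce a density goes back to \cite{TsujiiFat}; see \cite{BEFR} for random diffeomorphisms.

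\section{A class of piecewise affine maps}

Let $d,a\ge2$ and let
\[
f_i(x)=B_ix+v_i,\qquad B_i\in GL_d(\R),\quad v_i\in\R^d,\quad i=1,\dots,a.
\]
Let $K_1,\dots,K_a$ be disjoint bounded open subsets of $\R^d$, called the pieces, and define $f=f_i$ on $K_i$.

An ergodic $f$-invariant probability measure $\mu$ on $\bigcup K_i$ has a natural extension. This is a stationary sequence $(x_k,w_k)_{k\in\Z}$ with $x_k\in K_{w_k}$ and $x_{k+1}=f_{w_k}(x_k)$, where $x=x_0$ has law $\mu$. We write $w^-=(w_k)_{k<0}$ for the past, $w^+=(w_k)_{k\ge0}$ for the future, and
\[
w_{[m,n)}=w_m\cdots w_{n-1},\qquad B_{[m,n)}=B_{w_{n-1}}\cdots B_{w_m}.
\]
Let $\chi_1\ge\dots\ge\chi_d$ be the Lyapunov exponents, and $E^u$ and $E^s$ the unstable and stable Oseledets spaces. We call $\mu$ a \emph{hyperbolic SRB-measure} if the following conditions hold.
\begin{itemize}
\item[(A1)] The function $\log\dist(x,\bigcup\partial K_i)$ is $\mu$-integrable.
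\item[(A2)] No exponent is zero, and $\chi_1>0$.
\item[(A3)] The conditional law of $x$ given $w^-$ is absolutely continuous on the affine plane $x+E^u$, which is determined by $w^-$.
\end{itemize}

\begin{remark}
Condition (A1) is the usual assumption for maps with singularities. Together with (A2), it implies that the partition according to $w^-$ is subordinate to the unstable manifolds. So (A3) is the usual SRB property. The hyperbolicity need not be uniform.
\end{remark}

Logarithms are to the base $2$. Entropy and mutual information are denoted by $H$ and $I$. Let $[x]_r$ be the cube of the grid with mesh $r$ that contains $x$. The information dimension of $\mu$ is
\[
\dim\mu=\lim_{r\to0}\frac{H([x]_r)}{\log(1/r)},
\]
if the limit exists.

\section{The results}

\begin{theorem}\label{the:main}
Assume that the entries of the matrices $A_1,\dots,A_a$ and the vectors $v_1,\dots,v_a$ are algebraically independent over $\mathbb Q$. For Lebesgue almost every $t>0$, the branches $f_i(x)=tA_ix+v_i$ have the following properties, for every choice of pieces and every hyperbolic SRB-measure $\mu$.
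\begin{itemize}
\item[i)] If $\chi_1+\dots+\chi_d>0$, then $\mu$ is absolutely continuous with respect to Lebesgue measure on $\R^d$.
\item[ii)] If $\chi_1+\dots+\chi_d\le0$, then $f$ is injective on a set of full $\mu$-measure, and
\[
\dim\mu=k+\frac{\chi_1+\dots+\chi_k}{|\chi_{k+1}|},
\]
where $k$ is the largest integer with $\chi_1+\dots+\chi_k>0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Statements i) and ii) hold for Lebesgue almost every $(B_i,v_i)_{i=1}^a$, simultaneously for all pieces and all hyperbolic SRB-measures.
\end{corollary}

If the sum of the exponents is negative, then $\dim\mu<d$ and $\mu$ is not absolutely continuous. The threshold in i) is therefore sharp.

\section{Two conditions on the branches}

Algebraic independence is used only through the following lemma.

\begin{lemma}\label{lem:generic}
Let $A_i$ and $v_i$ be as in Theorem~\ref{the:main}.
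\begin{itemize}
\item[i)] For any sequence $w$, any $i\ne i'$ and any $d$ distinct integers $k\ge0$, the vectors $A_{[-k,0)}(v_i-v_{i'})$ are linearly independent.
\item[ii)] For $0<e<d$, the products along two different words of the same length have no common invariant subspace in $\bigwedge^e\R^d$, other than zero and the whole space.
\end{itemize}
\end{lemma}

\begin{proof}
The determinant in i) is an integer polynomial in the entries. If all $A_i$ equal $\operatorname{diag}(1,\dots,d)$ and $v_i-v_{i'}=(1,\dots,1)$, it is a non-zero generalised Vandermonde determinant. So the polynomial is not zero.

By \cite[Theorem 1.1]{BGGT}, $SL_d(\mathbb C)$ contains a non-abelian free group in which any two non-commuting elements generate a Zariski dense subgroup. Specialise the $A_i$ to free generators of a subgroup of rank $a$. The two words in ii) then do not commute, so they act irreducibly on $\bigwedge^e\mathbb C^d$. By Burnside's theorem, finitely many products of them span all endomorphisms of this space. This is again the non-vanishing of an integer polynomial.
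\end{proof}

\section{Proof of Theorem \ref{the:main}}

We put $t=e^\tau$ and $B_i=e^\tau A_i$. The results of Sections~\ref{sec:notation} and~\ref{sec:srb} hold for arbitrary branches.

\subsection{Notation and general theory}\label{sec:notation}

By a \emph{process} we mean an ergodic stationary sequence $w\in\{1,\dots,a\}^\Z$ for which the matrices $B_{w_k}$ satisfy (A2). Its entropy is $h$, and $\sigma$ is the shift. Let
\[
\lambda_1>\dots>\lambda_p>0>\lambda_{p+1}>\dots>\lambda_l
\]
be the distinct exponents and $E_1,\dots,E_l$ the Oseledets spaces. These spaces do not depend on $\tau$. The sum $E_{\le j}$ of the first $j$ spaces is a function of $w^-$, and the sum $E_{>j}$ of the others is a function of $w^+$. Put $u=\dim E^u$, let $\kappa^+$ be the sum of the positive exponents with multiplicities, and for $p\le j\le l$ put
\[
s_j=\sum_{p<i\le j}\dim E_i,\qquad \kappa_j=\sum_{p<i\le j}|\lambda_i|\dim E_i.
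\]
Thus $\chi_1+\dots+\chi_d=\kappa^+-\kappa_l$.

Let $\Pi^s$ and $\Pi^u$ be the projections of the splitting $E^s\oplus E^u$. The series
\begin{equation}\label{series}
X(z)=\sum_{k\ge0}e^{kz}\,\Pi^sA_{[-k,0)}v_{w_{-k-1}}-\sum_{k\ge1}e^{-kz}\,\Pi^uA_{[0,k)}^{-1}v_{w_{k-1}}
\end{equation}
converges when $\operatorname{Re}z$ is near $\tau$, and $X\circ\sigma=e^zA_{w_0}X+v_{w_0}$. The plane $X(z)+E^s$ is determined by $w^+$ and $z$. By hyperbolicity and recurrence, $x=X(\tau)$ gives the only stationary solution of $x_{k+1}=f_{w_k}(x_k)$. Let $x^j$ be the orthogonal projection of $x$ onto $E_{>j}^\perp$, so that $x^l=x$.

A function $Y$ of $w$ is called \emph{equivariant} if, given $w^+$, each of $Y$ and $Y\circ\sigma$ determines the other. Examples are the points $x^j$ and the subspaces $V$ with $V\circ\sigma=A_{w_0}V$. For subspaces the word will always have this second meaning. Put
\[
F(Y)=H(w_{-1}\mid Y,w^+).
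\]
This is the entropy lost in overlaps, and $F(Y)=h$ if $Y$ is constant. By the chain rule,
\begin{equation}\label{chain}
H(w_{[-n,0)}\mid Y,w^+)=nF(Y).
\end{equation}
The conditional law of $w$ given $(Y,w^+)$ is called the \emph{fibre} of $Y$. If $F(Y)>0$, the fibre has no atoms, by Birkhoff's theorem. We also have
\begin{equation}\label{predict}
F(Y)=\inf_q\E\bigl[-\log q(w_{-1}\mid Y,w^+)\bigr],
\end{equation}
where $q$ runs over the uniformly continuous probability kernels that are bounded away from zero. Applying \eqref{predict} to one letter at a time gives the following decoding principle.
\begin{itemize}
\item[(D)] Suppose that $\xi_n$ and $w_{[-k,0)}$ determine $(Y,w^+)\circ\sigma^{-k}$ up to an error that tends to zero in probability as $n\to\infty$, uniformly in $k\le(1-\eta)n$ for each $\eta>0$. Then $H(w_{[-n,0)}\mid\xi_n)\le nF(Y)+o(n)$.
\end{itemize}
Neither \eqref{chain}, \eqref{predict} nor (D) needs ergodicity.

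\begin{lemma}\label{lem:scale}
Let $V$ and $(V,Y)$ be equivariant, with $Y$ in a Euclidean space. Let $\cH$ be the $\sigma$-algebra generated by $V$ and $w^+$. If the two terms on the left are finite, then
\[
H([Y]_r\mid[Y\circ\sigma^m]_r,\cH)-H([Y\circ\sigma^m]_r\mid[Y]_r,\cH)=I(w_{[-m,0)};[Y]_r\mid\cH).
\]
As $r=2^{-k}\to0$, the right side increases to $m(F(V)-F(V,Y))$.
\end{lemma}

\begin{proof}
Let $\iota$ denote conditional information. Put $\xi=[Y]_r$, $\xi'=\xi\circ\sigma^m$, $\omega=w_{[0,m)}$ and $\cH'=\sigma^{-m}\cH$. Since $\cH$ is generated by $\cH'$ and $\omega$,
\[
\iota(\xi|\cH)-\iota(\xi'|\cH')=\iota(\xi|\xi',\cH)-\iota(\xi'|\xi,\cH)+\iota(\omega|\xi',\cH')-\iota(\omega|\cH').
\]
The left side is a coboundary and the right side is integrable, so the mean is zero. The last statement follows from \eqref{chain}.
\end{proof}

Given $w^+$, the point $x^j$ lies in a plane parallel to $E^s\cap E_{>j}^\perp$, on which the dynamics is affine. Covering the preimage of a cube by cubes gives, uniformly in $r$,
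\begin{equation}\label{cover}
H([x^j]_r\mid[x^j\circ\sigma^m]_r,w^+)\le m\kappa_j+o(m).
\end{equation}
Lemma~\ref{lem:scale} then implies that
\begin{equation}\label{easy}
F(x^j)\ge h-\kappa_j.
\end{equation}

\subsection{Properties of SRB-measures}\label{sec:srb}

A process is called \emph{regular} if $h>0$ and the law of $(w^-,w^+)$ is absolutely continuous with respect to the product of its marginals.

\begin{lemma}\label{lem:regular}
The itinerary of a hyperbolic SRB-measure is a regular process, and $h=\kappa^+$.
\end{lemma}

\begin{proof}
Let $\nu$ be the conditional law of $w^+$ given $w^-$. Let $\rho$ be the law of the itinerary of a point chosen uniformly in $\bigcup K_i$, continued by the letter $1$ if the orbit leaves this set. Let $C_n$ be the cylinder defined by $w_{[0,n)}$, and let $\Delta_n$ be the Jacobian of $B_{[0,n)}$ on $E^u$.

The points of $x+E^u$ that follow $w_{[0,n)}$ and end in $\bigcup K_i$ have $u$-dimensional volume $O(1/\Delta_n)$. Restrict $\nu$ to a set where the density in (A3) is bounded. By martingale convergence, this changes $\nu(C_n)$ by a factor tending to $1$ at almost every point of that set. Hence, almost surely,
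\begin{equation}\label{gibbs}
\limsup_{n\to\infty}\Delta_n\nu(C_n)<\infty.
\end{equation}

Let $0<\beta<\min|\lambda_i|$. By (A1) and Oseledets' theorem there is $c(w)>0$ such that, for all $k\ge0$,
\[
\dist\Bigl(x_{\pm k},\bigcup\partial K_i\Bigr)\ge c(w)2^{-\beta k},\qquad
\|B_{[0,k)}|_{E^s}\|,\ \|B_{[-k,0)}^{-1}|_{E^u}\|\le\frac{2^{-\beta k}}{c(w)}.
\]
Suppose that $c(w),c(\sigma^nw)\ge c$. Then all the points
\[
x+\xi+B_{[0,n)}^{-1}\eta,\qquad \xi\in E^s,\quad \eta\in E^u\circ\sigma^n,\quad |\xi|,|\eta|<c^2/2,
\]
follow $w_{[0,n)}$. By recurrence, $\limsup\Delta_n\rho(C_n)>0$ almost surely.

So $\liminf\nu(C_n)/\rho(C_n)<\infty$ almost surely, which implies that $\nu\ll\rho$. As $\rho$ does not depend on $w^-$, the joint law is absolutely continuous with respect to a product measure, and hence with respect to the product of its marginals. Finally, $\nu(C_n)/\rho(C_n)$ has a finite positive limit, and $-\frac1n\log\nu(C_n)\to h$. The two bounds give $h=\kappa^+$.
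\end{proof}

Let $V^*$ be the smallest subspace that contains $E^u(w')$ for almost every $w'$ in the fibre of $x$. It is a function of $(x,w^+)$. We have $A_{w_0}V^*\subset V^*\circ\sigma$, and equality holds since the dimensions have the same law. So $V^*$ is equivariant.

\begin{lemma}\label{lem:span}
If $\mu$ is a hyperbolic SRB-measure and $V^*=\R^d$, then $\mu$ is absolutely continuous.
\end{lemma}

\begin{proof}
We use \cite[Corollary 1.12]{DPR}, which can be stated as follows. Let $T_1,\dots,T_d$ be finite $\R^d$-valued measures on $\R^d$ whose divergences are finite measures. If a positive measure is absolutely continuous with respect to each $|T_i|$, and the vectors $\mathrm dT_i/\mathrm d|T_i|$ span $\R^d$ almost everywhere for it, then it is absolutely continuous with respect to Lebesgue measure.

Let $D\not\ni0$ be a closed ball with rational centre and radius. On the event $\Omega_D=\{E^u\cap D\ne\emptyset\}$, choose $e\in E^u\cap D$ as a measurable function of $w^-$. Define
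\[
T_D(\varphi)=\E\Bigl[1_{\Omega_D}\int_{-1}^1\varphi(x+re)\cdot e\,\mathrm dr\Bigr].
\]
This is an average of segments, so its divergence is a finite measure. By convexity, its direction lies in the cone spanned by $D$. An integrable density on $x+E^u$ has positive average over the segment from $-e$ to $e$ around almost every point where it is positive. So (A3) implies that the law of $x$ on $\Omega_D$ is absolutely continuous with respect to $|T_D|$.

The future is a function of $x$, and $V^*=\R^d$. Hence for $\mu$-almost every $x$ there are balls $D_1,\dots,D_d$ such that $\Prob(\Omega_{D_i}\mid x)>0$ for all $i$, and any vectors $e_i\in D_i$ are independent. There are countably many such tuples of balls. For each of them, apply the quoted result to the restriction of $\mu$ to the corresponding set of points $x$.
\end{proof}

\subsection{Equivariant subspaces}

We recall that an equivariant subspace of a linear cocycle is the sum of its intersections with the Oseledets spaces. Indeed, its forward images approach subspaces of this form, and their distances to the set of such subspaces all have the same law.

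\begin{lemma}\label{lem:rigid}
Let $w$ be a regular process and $V$ an equivariant subspace of $\R^d$.
\begin{itemize}
\item[i)] $V$ is a sum of Oseledets spaces.
\item[ii)] If $E^u\subset V\ne\R^d$, then $F(V)<h$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove the following claim: an equivariant subspace $W^-$ that is a function of $w^-$ is almost surely in general position with any subspace $W^+$ that is a function of $w^+$.

Let $0<e=\dim W^-<d$, and regard $W^-$ as a line in $\bigwedge^e\R^d$. Consider the subspaces of least dimension that contain this line with positive probability. Two of them contain it simultaneously with probability zero, so they are countably many. If $W^-\circ\sigma$ lies in such a subspace $\mathcal L$, then $W^-$ lies in $A_{w_0}^{-1}\mathcal L$, which is almost surely another one. By ergodicity, $W^-$ lies almost surely in one of them, $\mathcal L(w)$, and $\mathcal L\circ\sigma=A_{w_0}\mathcal L$.

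Let $\mathcal L_0$ be an atom of the law of $\mathcal L$. The probability that $\mathcal L=\mathcal L\circ\sigma^n=\mathcal L_0$ is bounded below for infinitely many $n$. Since $h>0$, two different words of the same length preserve $\mathcal L_0$. By Lemma~\ref{lem:generic}, $\mathcal L_0$ is the whole space. So $W^-$ almost surely avoids any fixed hyperplane of $\bigwedge^e\R^d$, and hence is in general position with any fixed subspace of $\R^d$. The claim follows from Fubini's theorem and regularity.

To prove i), suppose that $0\ne V\cap E_j\ne E_j$, and put
\[
W^+=(V\cap E_j)+E_{>j},\qquad W^-=(V\cap E_j)+E_{<j}.
\]
The cocycle on $E_{\ge j}/E_{>j}$ has only one exponent. So $A_{[0,m)}$ acts on the Grassmannians of these quotients with a bi-Lipschitz constant whose logarithm has mean $o(m)$. Apply Lemma~\ref{lem:scale} to $W^+$, represented by its orthogonal projection. It gives $m(h-F(W^+))\le o(m)$, so $F(W^+)=h$.

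By \eqref{chain}, $W^+$ is then independent of $w^-$ given $w^+$. Being a function of $w$, it is a function of $w^+$. By time reversal, $W^-$ is a function of $w^-$. But $W^-\cap W^+\ne0$ and $W^-+W^+\ne\R^d$, contrary to the claim.

In ii), the equality $F(V)=h$ would in the same way make $V$ a function of $w^+$. This contradicts the claim with $W^-=E^u$ and $W^+=V$.
\end{proof}

\subsection{Derivatives with respect to the parameter}\label{sec:jets}

The following proposition is the main part of the proof.

\begin{proposition}\label{prop:main}
For almost every $\tau$ the following holds for all regular processes. If $p\le j\le l$, if $V$ is a sum of Oseledets spaces, and if $F(V,x^j)>0$, then
\[
F(V,x^j)\le F(V)-\kappa_j.
\]
\end{proposition}

The case $j=p$ is trivial. The proof for $j>p$ occupies this section and the next two. Here we fix $\tau$ and a regular process with $F(V,x^j)>0$. The word \emph{fibre} refers to the fibre of $(V,x^j)$.

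For $w'$ in the fibre of $w$, let $X'$ be its series \eqref{series} and write
\[
\Phi(\varepsilon)=X'(\tau+\varepsilon)-X(\tau+\varepsilon)=\sum_{r\ge0}\Phi_r\varepsilon^r.
\]
Then $\Phi_r\in E^s$ for all $r$, and $\Phi_0\in E_{>j}$. Let $\cN_n$ be the smallest subspace of $\R^d[\varepsilon]/(\varepsilon^n)$ that contains $\Phi$ for almost every $w'$. It is constant on fibres. As for $V^*$, it is equivariant, now for the cocycle $e^\varepsilon B_{w_0}$. The Oseledets spaces of this cocycle are the $E_i[\varepsilon]/(\varepsilon^n)$. Put
\[
G_r=\{e\in\R^d:\varepsilon^re\in\cN_{r+1}\},\qquad V_r=E_{>j}+G_0+\dots+G_r.
\]
These spaces are equivariant and constant on fibres, and $V_0=E_{>j}$. By Lemma~\ref{lem:rigid} they are sums of Oseledets spaces.

\begin{lemma}\label{lem:filtration}
Almost surely $\Phi_r\in V_r$ for all $r$. Moreover, $V_n=E^s$ for some $n$.
\end{lemma}

\begin{proof}
The space $\cN_n$ is spanned by elements with all coefficients in a single $E_i$. If the lowest term of such an element has order $r$, then $G_r\cap E_i\ne0$. Hence $E_i\subset V_{r'}$ for all $r'\ge r$. This proves the first statement.

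Suppose that $\bigcup V_n\ne E^s$. Fix a typical fibre, and a linear form $\ell$ that vanishes on $\bigcup V_n$ but not on $E^s$. Then $\ell(X'(z))$ is the same analytic function for almost all $w'$ in the fibre. Put $\xi(w')=\ell\circ\Pi^s(w')\ne0$. Comparing the coefficients of $e^{kz}$ in \eqref{series}, we find constants $c_k$ such that
\begin{equation}\label{coeff}
\xi(w')A'_{[-k,0)}v_{w'_{-k-1}}=c_k\qquad(k\ge0).
\end{equation}
Here $A'$ denotes the products along $w'$, and the equations hold on a set $\Sigma$ of full measure in the fibre. We may assume that every cylinder that meets $\Sigma$ has positive measure.

Among the cylinders that fix finitely many of the most recent letters of the past and meet $\Sigma$, choose one, $C$, for which the affine span $\Xi$ of $\xi(\Sigma\cap C)$ has least dimension. Every subcylinder that meets $\Sigma$ has the same span. Take $w'\in\Sigma\cap C$.

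The fibre has no atoms. So there are infinitely many $k$ for which two different letters $i,i'$ extend $w'_{[-k,0)}$ to cylinders that meet $\Sigma$. On each of these two cylinders, \eqref{coeff} is a fixed affine equation for $\xi$, which must hold on all of $\Xi$. Subtracting the two equations gives
\[
\xi(w')A'_{[-k,0)}(v_i-v_{i'})=0.
\]
One pair $i,i'$ occurs for infinitely many $k$. This contradicts Lemma~\ref{lem:generic}.
\end{proof}

Fix $n$ with $V_n=E^s$ and put $\bV=(V,V_0,\dots,V_n)$. Let $\pi_r$ be the orthogonal projection onto $V_r^\perp$. Define
\[
Y(z)=\Bigl(\frac1{r!}\pi_rX^{(r)}(z)\Bigr)_{0\le r<n},\qquad Y=Y(\tau),\qquad J=\frac{\mathrm dY}{\mathrm dz}(\tau),
\]
where the projections are kept fixed when $z$ varies. By Lemma~\ref{lem:filtration}, $Y$ is constant on fibres. Hence
\begin{equation}\label{compare}
F(V,x^j)\le F(\bV,Y),\qquad F(\bV)\le F(V).
\end{equation}

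The vector $Y$ represents the Taylor polynomial of $X$ modulo $\bigoplus\varepsilon^rV_r$. Since the $V_r$ increase, this subspace is equivariant for $e^\varepsilon B_{w_0}$. So $(\bV,Y)$ is equivariant. Given $(\bV,w^+)$, the vector $Y$ lies in a plane parallel to $\bigoplus_r(E^s\cap V_r^\perp)$. On this plane $Y\mapsto Y\circ\sigma^m$ is affine, with linear part $T_m$ induced by $e^{m\varepsilon}B_{[0,m)}$. Thus $\|T_m^{\pm1}\|\le2^{Cm}$ for a constant $C$, and $\|T_m\|\to0$ almost surely.

The subspace
\[
S=\bigoplus_{0\le r<n}(V_{r+1}\cap V_r^\perp)
\]
has dimension $s=s_j$. It satisfies $T_mS=S\circ\sigma^m$, and $T_m$ acts on it as $B_{[0,m)}$ does on $\bigoplus V_{r+1}/V_r$. Therefore
\begin{equation}\label{det}
\frac1m\log|\det T_m|_S|\to-\kappa_j.
\end{equation}

\begin{lemma}\label{lem:velocity}
The differences $J(w')-J(w)$, with $w'$ in the fibre, span $S$.
\end{lemma}

\begin{proof}
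The difference equals $((r+1)\pi_r\Phi_{r+1})_{r<n}$, and it lies in $S$ by Lemma~\ref{lem:filtration}. So the span is the image of $\cN_{n+1}$ under this linear map. For $e\in G_{r+1}$ there is an element of $\cN_{n+1}$ equal to $\varepsilon^{r+1}e$ plus terms of higher order. The components of its image vanish below the index $r$, and the component $r$ is $(r+1)\pi_re$. Since $\pi_rG_{r+1}=V_{r+1}\cap V_r^\perp$, the map is onto $S$.
\end{proof}

\subsection{The dependence of the process on the parameter}

Suppose that Proposition~\ref{prop:main} is false. The counterexamples form a Borel set of pairs consisting of a parameter and a law of $w$. By the Jankov--von Neumann selection theorem, we can choose a counterexample measurably for each $\tau$ in a set $\Theta$ of positive measure. After shrinking $\Theta$ we may assume the following.
\begin{itemize}
\item The numbers $j$, $n$, $p$, the multiplicities, and the sets of indices that define the spaces in $\bV$ are constant.
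\item The numbers $|\lambda_i|$ and $\lambda_i-\lambda_{i+1}$ are bounded away from zero.
\item $\Theta$ is so short that all the series \eqref{series} converge exponentially fast on one bounded complex neighbourhood $\mathcal O$ of its convex hull.
\end{itemize}
Choose $\tau$ uniformly in $\Theta$, and then $w$ according to the selected law. Let $\cH$ be the $\sigma$-algebra generated by $\tau$, $\bV$ and $w^+$. By \eqref{compare}, it is enough to show that
\begin{equation}\label{goal}
\E\bigl[F(\bV)-F(\bV,Y)\bigr]\ge\E\kappa_j,
\end{equation}
where the quantities inside are regarded as functions of $\tau$.

By Oseledets' theorem, $E_{>i}$ and $E_{\le i}$ are exponentially close to singular subspaces of $A_{[0,N)}$ and $A_{[-N,0)}$. Truncate \eqref{series} after a small multiple of $N$ terms. We obtain $c>0$ such that almost surely, for large $N$, both $\bV$ and $X|_{\mathcal O}$ are within $2^{-cN}$ of functions of $w_{[-N,N)}$. By Egorov's theorem this holds uniformly on an event $G$ of probability as close to $1$ as we wish. We may assume that $X$ is uniformly bounded on $\mathcal O$ for $(\tau,w)\in G$.

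For a large integer $L$, put $N=\lceil2L/c\rceil$ and
\[
\omega=w_{[-N,0)},\qquad y=\bigl(w_{[0,N)},[\bV]_{2^{-C_1N}}\bigr).
\]
The constant $C_1>c$ is so large that $2^{C_1}$ exceeds the Lipschitz constants of the $A_i^{-1}$ on the Grassmannians. By Cauchy's estimates, on $G$ and for real $z$ near $\Theta$,
\begin{equation}\label{approx}
Y(z)=\text{(a function of $\omega$, $y$ and $z$)}+O(4^{-L}),
\end{equation}
and the first two derivatives of $Y(z)$ are bounded.

\begin{lemma}\label{lem:info}
We have $I(\omega;\cH\mid y)=o(L)$ and $I(\tau;\omega,y)=o(L)$. This remains true after conditioning on a fixed event of positive probability.
\end{lemma}

\begin{proof}
The selected laws are ergodic, so the law of $w$ given $\tau$ is determined by $w^+$. It follows that $H(w_{-1}\mid\bV,w^+)=\E F(\bV)$. Hence $H(\omega\mid y)\le N\E F(\bV)+o(N)$ by (D), while $H(\omega\mid\cH)=N\E F(\bV)$ by \eqref{chain}. This gives the first estimate.

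The same argument without $\bV$ gives $I(\tau;w_{[-N',N')})=o(N')$. Take $N'=\lceil C_1N/c\rceil$. With probability tending to $1$, the word $w_{[-N',N')}$ leaves only boundedly many possibilities for $y$, and $y$ has $2^{O(N)}$ values. So $H(\omega,y\mid w_{[-N',N')})=o(N)$, and the second estimate follows.

Conditioning on an event $\Omega$ turns a bound $b$ for mutual information into at most $(b+1)/\Prob(\Omega)$.
\end{proof}

\subsection{Entropy at small scales}

We now prove \eqref{goal}. Fix $\delta>0$. Given $\tau$, sample finitely many sequences independently from the fibre of $w$. Each has the same joint law with $\tau$ as $w$ has. They share $\bV$, $w^+$, $y$ and $Y$, but have different velocities $J$.

Take sufficiently many samples, and then choose $G$ sufficiently large. By Lemma~\ref{lem:velocity} there is an event $\Omega$ of probability at least $1-\delta$ on which the following holds. All the samples are in $G$, and for some $s+1$ of them the differences of the velocities form a basis of $S$ with determinant bounded away from zero. Below, the constants in $O(\cdot)$ may depend on $\delta$, but not on $m$ or $L$.

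Let $m$ be large, and let $M$ be a large integer with $\|T_m^{-1}\|\le2^M$. Remove from $\Omega$ the event $\|T_m\|>1$, which has probability less than $\delta$. Split what remains into finitely many events $\Omega_\alpha$. On each of them the choice of the $s+1$ samples is fixed, and their velocities are within $2^{-M}$ of fixed vectors $J^0,\dots,J^s$. Let $\omega^0,\dots,\omega^s$ be the corresponding past words. Until further notice, we condition on one $\Omega_\alpha$ of positive probability.

Put $Z=(\tau,Y)$, write $\cell{\xi}_k=[\xi]_{2^{-k}}$, and define
\[
H_k(\xi\mid\eta)=H\bigl(\cell{\xi}_{k+M}\bigm|\cell{\eta}_{k+M},\cell{Z}_k,y\bigr).
\]
Let $L$ be a multiple of $M$, and let $k$ run over $M,2M,\dots,L-M$. We write $a_k\gtrsim b_k$ if the average of $a_k-b_k$ over these $k$ is at least $-O(1)$ for all large $L$.

\medskip\noindent\emph{Step 1: one direction.}
The parameter $\tau$ has a bounded density. By Lemma~\ref{lem:info}, $H(\cell{\tau}_L\mid\omega^i,y)\ge L-o(L)$. The chain rule gives
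\[
H(\cell{\tau}_{k+M}\mid\cell{\tau}_k,\omega^i,y)\gtrsim M.
\]
Let $\tau_k$ be the left endpoint of $\cell{\tau}_k$, and let $Y^i(z)$ be the function $Y(z)$ of the $i$th sample. By Taylor's formula,
\[
Y-\tau J^i=Y^i(\tau_k)-\tau_kJ^i+O(2^{-k-M}).
\]
By \eqref{approx}, the data $(\cell{\tau}_k,\omega^i,y)$ therefore leave only $O(1)$ possibilities for $\cell{Y-\tau J^i}_{k+M}$ and $\cell{Z}_k$. Hence
\begin{equation}\label{line}
H_k(\tau\mid Y-\tau J^i)\gtrsim M,\qquad i=0,\dots,s.
\end{equation}

\medskip\noindent\emph{Step 2: all directions.}
Write $Z=\sum_{i=0}^s\zeta_i(1,J^i)+Z^\perp$, with $Z^\perp$ orthogonal to the vectors $(1,J^i)$. This change of coordinates has bounded distortion. Knowing $Y-\tau J^i$ is the same as knowing all coordinates except $\zeta_i$. So \eqref{line} says that $\zeta_i$ has entropy $\gtrsim M$ given the others. By the chain rule, $H_k(Z\mid Z^\perp)\gtrsim(s+1)M$.

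Let $\pi$ be the orthogonal projection whose kernel is spanned by the $J^i-J^0$. This kernel is within $O(2^{-M})$ of $S$. Given $\tau$, the vectors $Z^\perp$ and $\pi Y$ determine each other. Since $H_k(\tau)\le M$, we get
\begin{equation}\label{plane}
H_k(Y\mid\tau,\pi Y)\gtrsim sM.
\end{equation}

\medskip\noindent\emph{Step 3: conditioning on $\cH$.}
By \eqref{line}, $H_k(\tau)\gtrsim M$. Subtracting this from $H_k(Z)$ and summing over $k$ gives
\[
\sum_kH_k(Y\mid\tau)\le H(\cell{Y}_L\mid\cell{\tau}_L,y)+O(L/M)+o(L).
\]
By \eqref{approx} and Lemma~\ref{lem:info},
\[
I(\cell{Y}_L;\cH\mid\cell{\tau}_L,y)\le I(\omega^0;\cH\mid y)+O(1)=o(L).
\]
Moreover, since $Y$ is bounded,
\[
H(\cell{Y}_L\mid\cH)=\sum_kH(\cell{Y}_{k+M}\mid\cell{Y}_k,\cH)+O(M).
\]
Together these show that $I(\cell{Y}_{k+M};\cH\mid\cell{Y}_k,\cell{\tau}_{k+M},y)$ is $O(1)$ on average. The cube $\cell{Y}_{k+M}$ determines $\cell{\pi Y}_{k+M}$ up to $O(1)$ possibilities, so \eqref{plane} implies
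\begin{equation}\label{saturated}
H\bigl(\cell{Y}_{k+M}\bigm|\cell{\pi Y}_{k+M},\cell{Y}_k,\cH\bigr)\gtrsim sM.
\end{equation}

\medskip\noindent\emph{Step 4: the dynamics.}
Put $r=2^{-k-M}$. The conditions in \eqref{saturated} confine $Y$ to the $O(r)$-neighbourhood of a disc of radius $O(2^{-k})$ parallel to $S$. We have $\|T_m\|\le1$ and $\|T_m^{-1}\|\le2^M$. The image of this set therefore meets $O(2^{sM}|\det T_m|_S|)$ cubes of side $r$. Subtracting the logarithm of this number from \eqref{saturated} gives
\[
H\bigl([Y]_r\bigm|[Y\circ\sigma^m]_r,\cH\bigr)\gtrsim-\E\bigl[\log|\det T_m|_S|\bigm|\Omega_\alpha\bigr].
\]

We now remove the conditioning on $\Omega_\alpha$. By concavity of entropy and \eqref{det}, there is a value of $r$ for which
\[
H\bigl([Y]_r\bigm|[Y\circ\sigma^m]_r,\cH\bigr)\ge m\E\kappa_j-C\delta m-o(m)-O(1),
\]
with $C$ independent of $\delta$. On the other hand,
\[
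H\bigl([Y\circ\sigma^m]_r\bigm|[Y]_r,\cH\bigr)\le C\E\log^+\|T_m\|+C=o(m).
\]
Apply Lemma~\ref{lem:scale} for each $\tau$ and integrate. Dividing by $m$, letting $m\to\infty$ and then $\delta\to0$, we obtain \eqref{goal}. This proves Proposition~\ref{prop:main}.

\subsection{The final step}

Let $\tau$ be as in Proposition~\ref{prop:main}, and let $\mu$ be a hyperbolic SRB-measure for some pieces. By Lemma~\ref{lem:regular} its itinerary is regular and $h=\kappa^+$. The proposition with $V=0$, together with \eqref{easy}, gives
\begin{equation}\label{formula}
F(x^j)=\max\{0,h-\kappa_j\},\qquad p\le j\le l.
\end{equation}

\medskip\noindent\emph{Proof of i).}
Here $F(x)=h-\kappa_l>0$. The space $V^*$ is a sum of Oseledets spaces by Lemma~\ref{lem:rigid}, and it is a function of $(x,w^+)$. Hence
\[
h-\kappa_l=F(x)=F(V^*,x)\le F(V^*)-\kappa_l.
\]
So $F(V^*)=h$, and Lemma~\ref{lem:rigid} implies that $V^*=\R^d$. By Lemma~\ref{lem:span}, $\mu$ is absolutely continuous.

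\medskip\noindent\emph{Proof of ii).}
Now $F(x)=0$. The future is a function of $x$, so $x$ determines $x_{-1}$ almost surely. This is the statement on injectivity. Let $j$ be the least index with $\kappa_j\ge h$, and put
\[
D=s_{j-1}+\frac{h-\kappa_{j-1}}{|\lambda_j|}.
\]
We have to show that $\dim\mu=u+D$.

Let $r=2^{n\lambda_j}$. Given $w_{[-n,0)}$, the point $x$ lies in a fixed bounded set and in the image of that set under the corresponding composition of branches. Covering the intersection by cubes gives
\[
H([x]_r)\le nh+n\bigl((u+s_{j-1})|\lambda_j|-\kappa_{j-1}\bigr)+o(n)=(u+D+o(1))\log(1/r).
\]

For the lower bound, let $p<i\le j$ and $r=2^{n\lambda_i}$. The cube $[x^i]_r$ and the letters $w_{-k},w_{-k+1},\dots$ determine $x^i\circ\sigma^{-k}$ up to an error $2^{(n-k)\lambda_i+o(n)}$. By (D) and \eqref{formula},
\[
I(w_{[-n,0)};[x^i]_r\mid w^+)\ge n\min\{h,\kappa_i\}-o(n).
\]
By stationarity and \eqref{cover},
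\begin{align*}
H([x^i]_r\mid w_{[-n,0)},w^+)&\ge H([x^{i-1}\circ\sigma^n]_r\mid w^+)-O(1)\\
&\ge H([x^{i-1}]_r\mid w^+)-n\kappa_{i-1}-o(n).
\end{align*}
Adding the two inequalities, we find
\[
\liminf_{r\to0}\frac{H([x^i]_r\mid w^+)}{\log(1/r)}\ge\liminf_{r\to0}\frac{H([x^{i-1}]_r\mid w^+)}{\log(1/r)}+\frac{\min\{h,\kappa_i\}-\kappa_{i-1}}{|\lambda_i|}.
\]
Summing over $i$ gives $H([x]_r\mid w^+)\ge(D-o(1))\log(1/r)$.

It remains to show that $I([x]_r;w^+)\ge(u-o(1))\log(1/r)$. Up to an arbitrarily small probability, the space can be split into finitely many events with the following two properties. The density in (A3) is bounded at $x$, and every value of $E^u$ on the event is uniformly transversal to every value of $E^s$ on it.

Condition on such an event. The cube $[x]_r$ always meets the plane $x+E^s$, which is a function of $w^+$. It meets an independent copy of this plane with probability $O(r^u)$. So the mutual information is at least $u\log(1/r)-O(1)$. Removing the conditioning changes the weighted sum of these bounds by at most a constant. This completes the proof of Theorem~\ref{the:main}.

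\medskip\noindent\emph{Proof of Corollary~\ref{cor:main}.}
The branches that fail part ii) of Lemma~\ref{lem:generic} or the conclusion of Proposition~\ref{prop:main} form an analytic set, which is therefore measurable. For almost every $(A_i,v_i)$, it contains $(tA_i,v_i)$ only for a null set of $t$. By Fubini's theorem it has measure zero. Outside this set, \eqref{formula} and the arguments above apply.

\section{Application to uniformly hyperbolic maps}

Let $U\subset\R^d$ be bounded, open and convex, and let $\mathcal Z$ be a union of $b$ hyperplanes. Let $K_1,\dots,K_a$ be a partition of $U\setminus\mathcal Z$ into unions of its components. Let $Q$ be a non-degenerate quadratic form with $u\ge1$ positive squares. An affine plane of dimension $u$ is called \emph{unstable} if $Q\ge0$ on its direction. We assume that no hyperplane of $\mathcal Z$ contains an unstable plane. This corresponds to the bound on the slopes of the discontinuities in \cite{Persson}.

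Let $P$ be the open set of parameters $(B_i,v_i)_{i=1}^a$ such that, for all $i$,
\[
f_i(\overline{K}_i)\subset U,\qquad Q(B_i\xi)>Q(\xi)\ \text{ for }\xi\ne0,\qquad|\det B_i|>1.
\]
For example, cut the first $u$ sides of a cube into $N$ equal parts. Take linear parts that multiply these coordinates by $0.9N$ and the others by $0.9$. For large $N$ this gives a point of $P$, with $Q$ the standard form.

\begin{theorem}\label{the:open}
There is an open subset of $P$ of full Lebesgue measure on which the following holds. Every hyperbolic SRB-measure is absolutely continuous. If $\nu$ is normalised Lebesgue measure on $U$, then every weak limit point of $\frac1n\sum_{k<n}\nu\circ f^{-k}$ is an absolutely continuous invariant measure.
\end{theorem}

The condition on $Q$ is the usual cone condition. Unstable planes are mapped to unstable planes and are uniformly expanded, and $E^s$ is uniformly contracted. For any unstable direction $E$, the spaces $B_{[-k,0)}E$ converge uniformly to $E^u$, which depends continuously on $w^-$ and on the parameters.

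No assumption on the complexity of the discontinuities is needed, because of the next lemma. Compare \cite{Buzzi} for the expanding case.

\begin{lemma}\label{lem:complexity}
For almost every parameter, each sequence $x_{k+1}=f_{w_k}(x_k)$, $k\ge0$, visits $\mathcal Z$ at most $R=b(d+1)$ times.
\end{lemma}

\begin{proof}
Let $\{\ell=c\}$ be one of the hyperplanes. Put $B_i=tA_i$, and assume that $\ell(v_i)\ne c$ for all $i$. For $k\ge1$ we have $x_k=t^kA_{[0,k)}x_0+p_k(t)$, where $p_k$ is a polynomial with $p_k(0)=v_{w_{k-1}}$.

For any $d+1$ positive times $k$, choose a non-trivial relation $\sum\alpha_k\,\ell\circ A_{[0,k)}=0$. If $\ell(x_k)=c$ at all these times, then
\[
\sum\alpha_kt^{-k}\bigl(c-\ell(p_k(t))\bigr)=0.
\]
The left side has a pole at $t=0$, so this holds for only finitely many $t$. There are countably many words and sets of times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:open}]
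Let $f$ satisfy Lemma~\ref{lem:complexity} and lie outside the null set in the proof of Corollary~\ref{cor:main}. We show that the conclusion holds in a neighbourhood of $f$.

\medskip\noindent\emph{A Lasota--Yorke inequality.}
Fix $n$. Along an orbit, the next letter is forced unless the point is in $\mathcal Z$. So each point of $\overline U$ has a neighbourhood that meets at most $a^R$ of the cylinders $K_{\mathbf i}$ of length $n$. In this neighbourhood, each cylinder is cut out of $U$ by at most $bR$ hyperplanes. By compactness, the same neighbourhoods work for all parameters near $f$.

Let $\varphi$ be a function of bounded variation on an unstable plane, supported in $\overline U$. Restricting $\varphi$ to a convex set does not increase its variation. Using a partition of unity, we obtain
\[
\sum_{\mathbf i}\Var(1_{K_{\mathbf i}}\varphi)\le a^R2^{bR}\Var\varphi+C_n\|\varphi\|_1.
\]
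Pushing a density forward by $f_{\mathbf i}$ multiplies its variation by at most the norm of the inverse of $f_{\mathbf i}$ between the two planes. For a large fixed $n$ and all parameters near $f$, it follows that
\begin{equation}\label{LY}
\sum_{\mathbf i}\Var\bigl((f_{\mathbf i})_*(1_{K_{\mathbf i}}\varphi)\bigr)\le\tfrac12\Var\varphi+C\|\varphi\|_1.
\end{equation}

\medskip\noindent\emph{Limit measures.}
For a law of $(w^-,x)$ in which $w^-$ determines $x+E^u$, define its variation as the mean variation of the conditional density of $x$ on this plane. It is infinite if there is no density. The variation equals
\[
\sup_\xi\E\operatorname{tr}\bigl(\pi_{E^u}D_x\xi(w^-,x)\bigr),
\]
where $\pi_{E^u}$ is the orthogonal projection, and $\xi$ runs over the continuous vector fields with $|\xi|\le1$ and $D_x\xi$ continuous. So it is lower semicontinuous, jointly in the law and the parameters.

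Consider a stationary sequence with $x_k\in\overline K_{w_k}$, $x_{k+1}=f_{w_k}(x_k)$ and finite variation. The hyperplanes are uniformly transversal to the unstable planes. So the $\varepsilon$-neighbourhood of $\mathcal Z$ has probability $O(\varepsilon)$. The ergodic component is determined by $w^-$, and hence almost every component defines a hyperbolic SRB-measure.

Now slice $\nu$ by parallel unstable planes and iterate \eqref{LY}. Shift the resulting random orbit by a time chosen uniformly in a long interval, extending it arbitrarily to negative times. Every weak limit is a stationary sequence as above. Its variation is finite, by the formula with test fields and since $B_{[-k,0)}E\to E^u$. Thus the limit points in the theorem are mixtures of hyperbolic SRB-measures, and it is enough to prove the first statement.

Every hyperbolic SRB-measure has variation bounded by a constant that is uniform near $f$. To see this, approximate its conditional densities in mean $L^1$-norm by densities of finite variation, iterate \eqref{LY}, and use lower semicontinuity.

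\medskip\noindent\emph{Openness.}
Suppose that a sequence of parameters converging to $f$ has hyperbolic SRB-measures that are not absolutely continuous. For each of them, $V^*\ne\R^d$ by Lemma~\ref{lem:span}. By Lemma~\ref{lem:regular} and \eqref{easy},
\[
H(w_{-1}\mid x,V^*,w^+)=F(x)\ge\E\log|\det B_{w_0}|.
\]
Pass to a weak limit $(w_k,x_k,W_k)$ of the stationary sequences $(w_k,x_k,V^*\circ\sigma^k)$. It has finite variation, and satisfies $W_{k+1}=B_{w_k}W_k$ and $E^u\subset W_0\ne\R^d$. Conditional entropy is upper semicontinuous by \eqref{predict}, so
\[
H(w_{-1}\mid x,W_0,w^+)\ge\E\log|\det B_{w_0}|.
\]

The ergodic component of this sequence is determined by $(x,W_0,w^+)$. Almost every component defines a hyperbolic SRB-measure of $f$ whose exponents have positive sum. By \eqref{formula}, $F(x)=\E\log|\det B_{w_0}|$ on each of them. Since $H(w_{-1}\mid x,W_0,w^+)\le F(x)$, equality holds on almost every component.

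By the chain rule, $W_0$ is then independent of $w^-$ given $(x,w^+)$. So $W_0$ contains $E^u(w')$ for almost every $w'$ in the fibre of $x$, that is, $V^*\subset W_0\ne\R^d$. But we showed in the proof of Theorem~\ref{the:main} that $V^*=\R^d$ for $f$. This contradiction completes the proof.
\end{proof}

\end{document}
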